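\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{thm-restate}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\tS}{\widetilde{\Sigma}}
\newcommand{\tT}{\widetilde{T}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\eps}{\varepsilon}

\title{Optimal Face-Width for Hamiltonian Triangulations\\ and Spanning Walks on Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Confirming a conjecture of Thomassen, Yu proved in 1997 that a $5$-connected triangulation of a surface is Hamiltonian if its face-width is large enough. His bound is exponential in the Euler genus $g$, and it is known that no constant suffices. We determine the correct order of growth. For an absolute constant $C$, we prove that: (i) every $5$-connected triangulation of face-width at least $C\log g$ is Hamiltonian; (ii) every $4$-connected (resp., $3$-connected) graph of face-width at least $C\log g$ has a closed spanning walk that visits each vertex at most twice (resp., three times).

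These bounds are optimal up to the value of $C$. They follow from a geometric theorem: a graph of face-width $w$ can be drawn on a surface glued from unit squares so that every face has diameter $O(\log(gw)/w)$.
\end{abstract}

\section{Introduction}\label{S:intro}

In the plane, connectivity alone forces spanning cycles. Whitney~\cite{Whitney} proved in 1931 that $4$-connected planar triangulations are Hamiltonian, and Tutte~\cite{Tutte} extended this to all $4$-connected planar graphs. For $3$-connected planar graphs, Barnette~\cite{Barnette} found a spanning tree of maximum degree at most $3$, and Gao and Richter~\cite{GR} found a $2$-walk. Here, a \emph{$k$-walk} is a closed walk that visits every vertex at least once and at most $k$ times. Similar theorems hold on surfaces of very small genus~\cite{TY94,TY97}, but no fixed connectivity works on all surfaces.

The usual remedy is to require that the graph look planar locally. The \emph{face-width} of a graph embedded in a surface is the least number of times that a noncontractible closed curve meets the graph. Thomassen~\cite{ThoTrees} showed that a triangulation of an orientable surface has a spanning tree of maximum degree at most $4$ if its face-width exceeds an exponential function of the genus. Ellingham and Gao~\cite{EG} obtained maximum degree $3$ for $4$-connected triangulations. Thomassen also conjectured that $5$-connected triangulations of large face-width are Hamiltonian. Yu~\cite{Yu} proved this conjecture and generalized both tree theorems. For a surface with $\gamma$ handles or crosscaps, he showed that:
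\begin{itemize}
\item Every $5$-connected triangulation of face-width at least $96(2^\gamma-1)$ is Hamiltonian.
\item If the face-width is at least $48(2^\gamma-1)$, then every $4$-connected graph has a $2$-walk and every $3$-connected graph has a $3$-walk.
\end{itemize}

Archdeacon, Hartsfield and Little~\cite{AHL} showed that the face-width in these statements must grow with the genus. This leaves the question of how fast it must grow. Yu's exponential bounds are the best published ones that we know of. Our first result replaces the bound for Hamiltonicity by a logarithm. Throughout, $g$ denotes the Euler genus, and surfaces may be orientable or not.

\begin{restatable}{theorem}{mainHam}\label{thm:ham}
There is a constant $C$ such that every $5$-connected triangulation of a surface of Euler genus $g\geq3$ with face-width at least $C\log g$ has a contractible Hamiltonian cycle.
\end{restatable}

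Our second result does the same for spanning walks. It is not restricted to triangulations.

\begin{restatable}{theorem}{mainWalk}\label{thm:walk}
There is a constant $C$ such that every $3$-connected graph embedded in a surface of Euler genus $g\geq3$ with face-width at least $C\log g$ has a $3$-walk. If the graph is $4$-connected, then it has a $2$-walk.
\end{restatable}

A graph with a $k$-walk has a spanning tree of maximum degree at most $k+1$~\cite{JW}. Hence, the theorems of Thomassen and of Ellingham and Gao also hold at logarithmic face-width. A single family of examples shows that all of these bounds are tight.

\begin{restatable}{theorem}{mainLower}\label{thm:lower}
There is a constant $c>0$ such that, for every sufficiently large $g$, some orientable surface of Euler genus at most $g$ has a $5$-connected triangulation of face-width at least $c\log g$ with no $5$-walk and no spanning tree of maximum degree at most $5$.
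\end{restatable}

Since the earlier results cover Euler genus at most $2$, the three theorems answer the question.

\begin{corollary}
The least face-width that forces a Hamiltonian cycle in all $5$-connected triangulations of surfaces of Euler genus at most $g$ is $\Theta(\log g)$. The same holds for $2$-walks and spanning trees of maximum degree at most $3$ in $4$-connected graphs, and for $3$-walks and spanning trees of maximum degree at most $4$ in $3$-connected graphs.
\end{corollary}

\subsection{Related Problems}
The conclusions of Yu's theorems have been refined in several directions, among them Hamiltonian-connectedness~\cite{Kawarabayashi}, long cycles~\cite{BMT}, and spanning subgraphs with few vertices of large degree~\cite{KNO}. These works also assume that the face-width is large in terms of the genus.

For coloring, the analogous quantitative question has been answered. Thomassen~\cite{ThoFive} proved that an embedded graph is $5$-colorable if its noncontractible cycles are exponentially long in $g$. Postle and Thomas~\cite{PT} showed that logarithmic length suffices. Their method bounds the size of critical subgraphs, and so it relies on colorability being inherited by subgraphs. Hamiltonicity has no such property.

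\subsection{Techniques}
The classical proofs cut the surface along planarizing cycles~\cite{ThoFive,Yu}, one handle at a time, and each cut loses a constant factor of the width. We treat all handles at once by means of the following theorem. A \emph{square tiling} of a surface of Euler genus $g$ is a cell decomposition with one vertex and $g-1$ quadrilateral faces, each carrying the metric of a Euclidean unit square.

\begin{restatable}{theorem}{mainDraw}\label{thm:draw}
There is a constant $C_0$ with the following property. If a graph $G$ is embedded with face-width $w\geq4$ in a surface $\Sigma$ of Euler genus $g\geq3$, then $\Sigma$ has a square tiling such that, in the universal cover, every lifted face of $G$ has diameter at most $C_0\log(gw)/w$.
\end{restatable}

Thus, once $w$ is a large multiple of $\log g$, the faces of $G$ are tiny compared with the squares. Every remaining construction is local, and its constants do not depend on $g$.

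In the same range, comparing areas shows that $G$ has $\Omega(gw^2/\log^2(gw))$ faces. For $w\leq g^{O(1)}$, this is the discrete form~\cite{CHM} of Gromov's systolic inequality~\cite{Gromov}. So Theorem~\ref{thm:draw} may be read as a Lipschitz version of that inequality. The closest statement that we know of is due to Guth~\cite{Guth}: an orientable surface of large systole has a contracting map of degree one onto the unit sphere.

Several tools come from elsewhere. Our analysis of random ball growing follows the work on Steiner point removal of Kamma, Krauthgamer and Nguyen~\cite{KKN}, Cheung~\cite{Cheung} and Filtser~\cite{Filtser}, and its output is a variant of the shortcut partitions of Chang et al.~\cite{Shortcut}. We also use Dress's retraction onto the injective hull~\cite{Dress,Lang}, and Y.~Colin de Verdi\`ere's extension of Tutte's spring theorem to surfaces~\cite{CdV}.

\section{Overview of Our Proofs}\label{S:overview}

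\subsection{The Drawing}
We first subdivide $G$ into a triangulation and contract edges until the diameter is $O(gw)$, without creating a short noncontractible cycle. After this, distances in the universal cover are governed by $(gw)^{O(1)}$ paths of length at most $w/4$.

Next, we find disjoint trees of radius at most $w/4$ such that each of these paths can be rerouted through the trees, using only $O(\log(gw))$ edges outside them. The detours are short, so they preserve homotopy classes. We contract a spanning tree that contains all of our trees and read off a square tiling. The contraction shrinks \emph{long} distances by a factor of $\lambda=O(\log(gw)/w)$, although a single edge may still cross a whole square.

Two steps remove this defect. The lifted tiling, with the $\ell_\infty$ metric on each square, is an injective metric space. This lets us spread the shrinking evenly, so that \emph{every} edge has length at most $\lambda$. The resulting map may fold the surface, and we unfold it by minimizing an energy that penalizes long edges.

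\subsection{Spanning Cycles and Walks}
Around each vertex of the lifted tiling we grow a finite set of vertices of the lifted graph, called a \emph{country}. The countries are disjoint translates of one another. As the faces are tiny, we can arrange that each leftover component, called a \emph{hole}, touches at most three countries.

For spanning walks, we take maximal $2$-connected countries. A hole then has at most one neighbor in each country. Hence, a $4$-connected graph has no holes, and in a $3$-connected graph each hole costs one extra visit to one vertex.

For Hamiltonian cycles, we take maximal $3$-connected countries. A hole is then surrounded by a cycle of length five or six, and distinct holes are far apart. We cover each hole by a detour that replaces one boundary edge of a country. The fifth unit of connectivity allows us to force a Hamiltonian cycle of the country through all of these edges.

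\section{Preliminaries}\label{S:prelim}

All constants hidden in $O(\cdot)$ are absolute. For a vertex set $Y$, let $N(Y)$ be the set of vertices outside $Y$ with a neighbor in $Y$, and let $N[Y]=Y\cup N(Y)$. A vertex set is \emph{connected} if it is nonempty and induces a connected graph. The graphs in Theorems~\ref{thm:ham}--\ref{thm:lower} are simple, and so are all triangulations. Graphs obtained by contraction may have loops and parallel edges.

\medskip
\noindent\textbf{Surfaces.}
Let $\Sigma$ be a closed connected surface of Euler genus $g=2-\chi(\Sigma)\geq3$. All given embeddings are cellular. The universal cover $\tS$ is a plane, and its deck group $\Pi$ is torsion-free. The preimage in $\tS$ of an embedded graph $G$ is denoted by $\tG$. A map is \emph{equivariant} if it commutes with the action of $\Pi$.

The \emph{edge-width} is the length of a shortest noncontractible cycle. For triangulations, it equals the face-width. We use the following standard facts~\cite{MT}. Every noncontractible closed walk contains a noncontractible cycle. Deleting a vertex lowers the face-width by at most one, and a graph of positive face-width has a noncontractible cycle. In a $3$-connected graph of face-width at least $3$, every face is bounded by a cycle. Finally, pairwise disjoint noncontractible cycles fall into at most $3g$ homotopy classes, and two disjoint homotopic ones bound an annulus. Thus, we have the following.

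\begin{proposition}\label{P:annulus}
Among any $6g+1$ pairwise disjoint noncontractible cycles in $\Sigma$, one lies in an annulus bounded by two others.
\end{proposition}

Connectivity passes to the universal cover in the following form.

\begin{observation}\label{O:lift}
Let $k\leq5$, and let $G$ be $k$-connected with face-width at least $5$. Then $|N(Y)|\geq k$ for every finite nonempty $Y\subseteq V(\tG)$.
\end{observation}
\begin{proof}
Suppose that $|N(Y)|<k$. Let $S$ be the projection of $N(Y)$ to $G$, and let $\widetilde S$ be the preimage of $S$. The graph $G-S$ is connected and has a noncontractible cycle, so every component of $\tG-\widetilde S$ is infinite. Such a component cannot meet $Y$, and hence $Y\subseteq\widetilde S$. But then a vertex of $Y$ projects to a vertex with all of its neighbors in $S$, whereas $G$ has minimum degree at least $k$.
\end{proof}

\medskip
\noindent\textbf{Plane Graphs.}
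A cycle in the plane \emph{encloses} the points of its open interior. A \emph{near-triangulation} is a finite simple $2$-connected plane graph whose bounded faces are triangles. Its \emph{interior} vertices are those not on the outer cycle. In a triangulation of the whole plane, all vertices are interior. The following facts are well known. For the last one, note that $N[x]$ is spanned by a wheel, and that the wheels of adjacent vertices share at least four vertices.

\begin{observation}\label{O:tri}
In a near-triangulation, or in a locally finite triangulation of the plane:
\begin{enumerate}
\item[(a)] If $Y$ is a finite connected set of interior vertices, then the boundary of the union of the faces incident with $Y$ contains a cycle that encloses $Y$. Its vertices lie in $N(Y)$.
\item[(b)] If a cycle $Z$ encloses a vertex and has no chord inside, then the enclosed vertices form a connected set. This set contains the third vertex of the inner face at each edge of $Z$.
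\item[(c)] If $Y$ is a connected set of interior vertices, then $N[Y]$ induces a $3$-connected graph.
\end{enumerate}
\end{observation}

\begin{proposition}[\cite{Tutte,ThoPaths}]\label{P:tutte}
Let $H$ be a $2$-connected plane graph, and let $e,e'$ be edges of its outer cycle. Then $H$ has a cycle $P$ through $e$ and $e'$ such that every component of $H-V(P)$ has at most three neighbors, and at most two if it meets the outer cycle.
\end{proposition}

A \emph{circuit graph} is a $2$-connected plane graph $H$ such that, for every set $S$ of two vertices, each component of $H-S$ meets the outer cycle. Deleting a vertex from a $3$-connected planar graph leaves a circuit graph whose outer cycle contains all neighbors of that vertex.

\begin{proposition}[\cite{GR}]\label{P:walk}
Let $x,y$ be vertices on the outer cycle of a circuit graph. Then the graph has a $2$-walk that visits each of $x$ and $y$ exactly once.
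\end{proposition}

\medskip
\noindent\textbf{Injective Spaces.}
A metric space $(Y,d)$ is \emph{injective} if every family of closed balls $B(p_i,r_i)$ with $r_i+r_j\geq d(p_i,p_j)$ for all $i,j$ has a common point.

\begin{proposition}[\cite{MaiTang}; see~\cite{Miesch}]\label{P:inj}
A locally finite $\mathrm{CAT}(0)$ cube complex is injective in the path metric $d_\infty$ obtained by giving each cube the $\ell_\infty$ norm.
\end{proposition}

Let $\Delta(Y)$ be the set of functions $f\colon Y\to\mathbb R$ with $f(p)+f(q)\geq d(p,q)$ for all $p,q\in Y$. For $f\in\Delta(Y)$, put $f^*(p)=\sup_q(d(p,q)-f(q))$.

\begin{proposition}[\cite{Dress}; Proposition~3.1 in~\cite{Lang} and its proof]\label{P:dress}
For $f\in\Delta(Y)$, the iterates of $f\mapsto\frac12(f+f^*)$ converge pointwise to a minimal element $\rho(f)$ of $\Delta(Y)$. Moreover, $\|\rho(f)-\rho(f')\|_\infty\leq\|f-f'\|_\infty$ for all $f,f'\in\Delta(Y)$.
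\end{proposition}

\medskip
\noindent\textbf{Balanced Maps.}
The next result is Tutte's spring theorem for surfaces. It is usually stated for orientable surfaces. The nonorientable case follows by applying it to the orientable double cover.

\begin{proposition}[\cite{CdV}; see also~\cite{HS,LWZ}]\label{P:spring}
Let $T$ be a triangulation of $\Sigma$, and give $\Sigma$ a smooth metric of negative curvature. Let $\psi\colon V(\tT)\to\tS$ be equivariant. Suppose that, for some positive $\Pi$-invariant edge weights $c_e$, every vertex $x$ satisfies
\[\sum_{y\in N(x)}c_{xy}\,\exp^{-1}_{\psi(x)}\psi(y)=0.\]
Then $\psi$ extends to an equivariant homeomorphism of $\tS$ that maps every edge of $\tT$ to a geodesic segment.
\end{proposition}

\section{Drawings with Small Faces}\label{S:draw}

In this section we prove Theorem~\ref{thm:draw}. We fix a triangulation $T$ of $\Sigma$ with edge-width at least $w\geq4$.

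\subsection{Reducing the Diameter}

A function $\ell\colon E(T)\to\{0,1\}$ is \emph{admissible} if every noncontractible closed walk has $\ell$-length at least $w$. The next lemma is in the spirit of the size bounds for irreducible triangulations~\cite{GRS}, but we need the dependence on $w$ to be polynomial.

\begin{lemma}\label{L:diam}
There is an admissible function $\ell$ for which $T$ has diameter at most $14gw$.
\end{lemma}
\begin{proof}
The constant function $1$ is admissible. Choose an admissible $\ell$ with as few edges of length $1$ as possible, and call these edges \emph{long}. Lengths and distances in this proof refer to $\ell$. A noncontractible cycle of length exactly $w$ is \emph{tight}. By minimality, every long edge lies on a tight cycle.

Let $x,y$ be vertices of a tight cycle at distance $0$. A path of length $0$ between them forms a closed walk with each of the two $x$--$y$ arcs of the cycle. One of these walks is noncontractible, so its arc has length $w$. Therefore,
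\begin{equation}\label{eq:arc}
\text{one of the two $x$--$y$ arcs of the tight cycle has length $0$.}
\end{equation}
In particular, the ends of a long edge are not at distance $0$, and so no face has exactly one long edge.

\begin{claim}\label{C:face}
Every vertex $u$ is at distance $0$ from a face with three long edges.
\end{claim}
\begin{proof}
Suppose not. Let $U$ be the set of vertices at distance $0$ from $u$. Some long edge $e$ has an end in $U$. Let $U'\neq U$ be the set of vertices at distance $0$ from its other end. A face that contains a $U$--$U'$ edge has exactly two long edges, and both are $U$--$U'$ edges. Hence, some cycle of the dual graph crosses $e$ and crosses only $U$--$U'$ edges. Sliding each crossing to the end in $U$ deforms this curve into a closed walk of length $0$. So the curve is contractible.

A tight cycle through $e$ crosses the curve an even number of times, and thus contains a second $U$--$U'$ edge $e'$. Apply~\eqref{eq:arc} to the ends of $e$ and $e'$ in $U$, and then to their ends in $U'$. It follows that the tight cycle has length $2<w$, a contradiction.
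\end{proof}

Suppose that the diameter exceeds $14gw\geq6g(2w+1)$. Then there are $6g+1$ vertices at pairwise distance more than $2w$. For each of them, take a face as in Claim~\ref{C:face}, an edge of this face at distance $0$ from the vertex, and a tight cycle through that edge. These cycles are at pairwise distance more than $w$. By Proposition~\ref{P:annulus}, one of them, say $Z$, lies in an annulus $A$ bounded by two others. Let $f$ be the face chosen for $Z$. Every tight cycle through an edge of $f$ meets $Z$, and therefore lies in $A$.

Let $\omega$ be an integer $1$-cocycle that generates $H^1(A;\mathbb Z)$. It takes the value $\pm1$ on the noncontractible cycles in $A$, and $0$ on the others. Thus, the weights $\ell(xy)-w\,\omega(x,y)$ on the directed edges of $A$ have no negative cycle. Adding the coboundary of a shortest-path potential to $w\omega$ gives a cohomologous cocycle $\theta$ with $\theta(x,y)\leq\ell(xy)$ on every directed edge. On a suitably oriented tight cycle in $A$, both $\theta$ and $\ell$ sum to $w$, so they agree on each of its edges. Hence, $\theta$ is $\pm1$ on all three edges of $f$. This is impossible, since $\theta$ sums to $0$ around $f$.
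\end{proof}

\subsection{Rerouting through Few Trees}

The proof of the next lemma is a single-scale form of the detour analysis in~\cite{KKN,Cheung,Filtser}.

\begin{lemma}\label{L:trees}
Let $M,L\geq1$ be integers, and put $K=\ln(4M(L+1))$. Let $\mathcal P$ be a family of at most $M$ walks in a finite graph, each with at most $L$ edges. Then the graph contains pairwise disjoint trees of radius at most $L$ with the following property. The vertex sequence of each walk in $\mathcal P$ can be partitioned into at most $44K$ intervals, each of which begins and ends in a common tree.
\end{lemma}
\begin{proof}
Let $n=M(L+1)$ and $p=K/L$, and note that $K>2$. If $p\geq1/10$, then single-vertex trees suffice. So assume that $p<1/10$, and put $s=\lfloor1/(10p)\rfloor$.

While some vertex $v$ of a walk in $\mathcal P$ remains, we take the first such vertex and draw an independent integer $r\geq0$ with $\Pr[r\geq t]=(1-p)^t$. We remove the ball of radius $r$ around $v$ in the remaining graph, and keep a breadth-first search tree of this ball. There are at most $n$ rounds. Hence, some radius exceeds $L$ with probability at most $ne^{-K}=1/4$.

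Fix a walk in $\mathcal P$. Divide its positions into $m$ blocks of at most $s+1$ consecutive positions, where
\[m\leq10p(L+1)+1\leq11K.\]
Initially, all positions are \emph{active}. A round is a \emph{hit} if its ball contains the vertex at some active position. In that case, we record the interval from the first to the last such position, and deactivate all positions in this interval. Thus, the vertices at active positions always belong to the remaining graph, and no position is active at the end.

The ends of a new interval lie outside all earlier intervals. So any two recorded intervals are nested or disjoint, and the maximal ones partition the walk. Each of them begins and ends in a common tree. It remains to bound the number of hits.

A \emph{slice} is a maximal run of consecutive active positions within one block. There are initially $m$ slices, and a hit increases their number by at most one. In a given round, consider an active position whose vertex is nearest to $v$ in the remaining graph, say at distance $t$. The round is a hit exactly when $r\geq t$. Call the hit \emph{good} if $r\geq t+s$, and \emph{bad} otherwise. The interval of a good hit contains the whole slice of that position, so the number of slices decreases. Given the past and the event $r\geq t$, the hit is good with probability $(1-p)^s\geq9/10$.

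Let $h=\lceil44K\rceil\geq4m$. If there are at least $h$ hits, then at least $(h-m)/2\geq3h/8$ of the first $h$ are bad. The number of bad hits among the first $h$ is stochastically dominated by a binomial variable with parameters $h$ and $1/10$. By Hoeffding's inequality, this event has probability at most $\exp(-2h(3/8-1/10)^2)\leq e^{-K}$. A union bound over $\mathcal P$ shows that the construction succeeds with probability at least $1/2$.
\end{proof}

We now construct the tiling. For a square tiling of $\Sigma$, let $d$ and $d_\infty$ be the path metrics on $\tS$ given by the Euclidean norm and the $\ell_\infty$ norm on the squares. Thus, $d_\infty\leq d\leq\sqrt2\,d_\infty$. Every vertex of the lifted tiling lies in $4g-4\geq4$ squares, so the lifted tiling is a locally finite $\mathrm{CAT}(0)$ square complex. We write $\dist$ for graph distance.

\begin{lemma}\label{L:coarse}
There are a square tiling of $\Sigma$, an equivariant map $\kappa\colon V(\tT)\to\tS$, a number $\lambda=O(\log(gw)/w)$ and a finite number $B$ such that, for all $x,y\in V(\tT)$,
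\[d_\infty(\kappa(x),\kappa(y))\leq\lambda\dist(x,y)+B.\]
\end{lemma}
\begin{proof}
Contracting an embedded forest is homotopic to a homeomorphism of surfaces, so we regard the contracted graph as embedded in $\Sigma$ again. Take $\ell$ from Lemma~\ref{L:diam}, and contract a maximal forest of edges of length $0$. The resulting graph $T_1$ has edge-width at least $w$ and diameter at most $14gw$. The induced map $V(\tT)\to V(\tT_1)$ is equivariant and does not increase distances. It therefore suffices to define $\kappa$ on $\tT_1$. Put $L=\lfloor w/4\rfloor$.

Take a breadth-first search tree of $T_1$, and add $g$ edges so that the resulting subgraph has a single face, which is a disk. Let $H$ be the union of these $g$ edges and the tree paths from their ends to the root. Then $\Sigma\setminus H$ is an open disk, and $H$ has at most $b=29g^2w$ edges and at most $b$ vertices. A \emph{domain} is the closure of a component of $\tS\setminus\tH$. The domains form one $\Pi$-orbit. Each contains at most $2b$ vertices of $\tH$, and these are at pairwise distance at most $b$.

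Call a pair of vertices of $\tH$ \emph{basic} if they lie in a common domain or are at distance at most $L$ in $\tT_1$. As $2L<w$, a ball of radius $L$ contains at most one lift of each vertex. So there are at most $5b^2$ orbits of basic pairs. For one pair $x,y$ in each orbit, cut a shortest $x$--$y$ path into $\lceil\dist(x,y)/L\rceil\leq b$ subpaths with at most $L$ edges each. Let $\mathcal P$ consist of the projections of these subpaths to $T_1$. Apply Lemma~\ref{L:trees} with $M=5b^3$, and put $\tau=44K=O(\log(gw))$.

Extend the resulting trees to a spanning tree $S$ of $T_1$, and contract $S$. Among the remaining loops, choose $g$ whose complement is a disk. Cutting along them gives a $2g$-gon, in which every other loop runs between corners. Divide this polygon into $g-1$ quadrilaterals by diagonals from one corner. This is our square tiling. Each lift of $S$ is contracted to a vertex of the lifted tiling, and this defines $\kappa$. Every corner of the polygon shares a square with the chosen corner. Hence, adjacent vertices of $\tT_1$ have images at $d_\infty$-distance at most $2$.

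Consider a lift of a walk in $\mathcal P$ and one of its intervals. In $T_1$, the interval and the tree path between its ends form a closed walk with at most $3L<w$ edges. This walk is contractible, so the two ends of the lifted interval lie in the same lift of $S$. Only the edges between consecutive intervals contribute, and thus the ends of the lifted walk have images at distance at most $2\tau$. Consequently,
\begin{equation}\label{eq:basic}
d_\infty(\kappa(x),\kappa(y))\leq2\tau\lceil\dist(x,y)/L\rceil\quad\text{for every basic pair }x,y.
\end{equation}

Put $\lambda=6\tau/L$. We show by induction on $\dist(x,y)$ that all $x,y\in V(\tH)$ satisfy the inequality of the lemma with $B=2\tau$. If $\dist(x,y)\leq L$, this follows from~\eqref{eq:basic}. Otherwise, take a shortest $x$--$y$ path. Let $x'$ be its last vertex in $\tH$ within distance $L$ of $x$, and let $x''$ be its next vertex in $\tH$. Then $x'$ and $x''$ lie in a common domain, and $\dist(x,x'')>L$. By~\eqref{eq:basic},
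\[d_\infty(\kappa(x),\kappa(x''))\leq2\tau+2\tau\bigl(\dist(x',x'')/L+1\bigr)\leq\lambda\dist(x,x'').\]
Now apply the induction hypothesis to $x''$ and $y$. Finally, every vertex of $\tT_1$ is within distance $14gw$ of $\tH$. So the inequality holds for all pairs after increasing $B$.
\end{proof}

\subsection{From a Coarse Map to an Embedding}

We keep the tiling and the number $\lambda$ from Lemma~\ref{L:coarse}. First, we remove the additive term $B$.

\begin{lemma}\label{L:lip}
There is an equivariant map $\varphi\colon V(\tT)\to\tS$ such that $d_\infty(\varphi(x),\varphi(y))\leq\lambda$ for every edge $xy$ of $\tT$.
\end{lemma}
\begin{proof}
Let $Y=(\tS,d_\infty)$. For $x\in V(\tT)$ and $p\in Y$, define
\[f_x(p)=\sup_{z\in V(\tT)}\bigl(d_\infty(p,\kappa(z))-\lambda\dist(x,z)\bigr).\]
By Lemma~\ref{L:coarse}, we have $d_\infty(p,\kappa(x))\leq f_x(p)\leq d_\infty(p,\kappa(x))+B$. Hence, $f_x\in\Delta(Y)$. Moreover, $\|f_x-f_y\|_\infty\leq\lambda$ for every edge $xy$, and $f_{\gamma x}(\gamma p)=f_x(p)$ for all $\gamma\in\Pi$.

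Let $f$ be a minimal element of $\Delta(Y)$. By Proposition~\ref{P:inj}, the balls $B(p,f(p))$, for $p\in Y$, have a common point $q$. Then $d_\infty(q,\cdot)\leq f$, and equality holds by minimality. So $\rho(f_x)=d_\infty(\varphi(x),\cdot)$ for a unique point $\varphi(x)$. The definition of $\rho$ commutes with isometries, and therefore $\varphi$ is equivariant. By Proposition~\ref{P:dress}, every edge $xy$ satisfies
\[d_\infty(\varphi(x),\varphi(y))=\|\rho(f_x)-\rho(f_y)\|_\infty\leq\lambda.\qedhere\]
\end{proof}

\begin{lemma}\label{L:homeo}
There is an equivariant homeomorphism of $\tS$ that maps every face of $\tT$ to a set of $d$-diameter $O(\lambda)$.
\end{lemma}
\begin{proof}
We first pass to a smooth metric. Identify each square with the regular hyperbolic quadrilateral with angles $\pi/3$, drawn as a centered square in the Klein model. This respects the gluings and changes distances by at most an absolute factor. The new metric is hyperbolic except at the vertex, where the total angle is $(4g-4)\pi/3>2\pi$. Near the vertex, it has the form $dr^2+(a\sinh r)^2d\theta^2$ with $a>1$.

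Fix a small $\eta$ with $0<\eta\leq\lambda$. On $[0,\eta]$, replace $a\sinh r$ by a smooth function $f(r)$ that equals $\sinh r$ near $0$, equals $a\sinh r$ near $\eta$, and has $f''(r)>0$ for $r>0$. This is possible because $1<a\sinh(\eta)/\eta<a\cosh\eta$. The curvature in the modified disk is $-f''/f$, so we obtain a smooth metric of negative curvature. Let $d'$ be its distance function on $\tS$. The lifts of the modified disk have diameter at most $2\eta$, both before and after the change, and their mutual distances are bounded below by an absolute constant. Therefore,
\begin{equation}\label{eq:compare}
d'=O(d+\lambda)\qquad\text{and}\qquad d=O(d'+\lambda).
\end{equation}

For an equivariant map $\psi\colon V(\tT)\to\tS$ and an edge $e$ of $T$, let $\ell_e(\psi)$ be the $d'$-distance between the images of the ends of a lift of $e$. By Lemma~\ref{L:lip} and~\eqref{eq:compare}, there is a positive $\mu=O(\lambda)$ with $\ell_e(\varphi)\leq\mu$ for all $e$. Put $\alpha=\mu^{-2}\ln|E(T)|$, and choose $\psi$ to minimize
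\[\mathcal E(\psi)=\sum_{e\in E(T)}\exp\bigl(\alpha\,\ell_e(\psi)^2\bigr).\]
The minimum exists, since maps of $T$ to $\Sigma$ in a fixed homotopy class with geodesic edges of bounded length form a compact set. From $\mathcal E(\psi)\leq\mathcal E(\varphi)\leq\exp(2\alpha\mu^2)$, we get $\ell_e(\psi)\leq\sqrt2\,\mu$ for every $e$.

Squared distance is smooth in $(\tS,d')$, and the gradient of $\mathcal E$ vanishes at $\psi$. This is exactly the condition of Proposition~\ref{P:spring}, with weights $c_e=\exp(\alpha\,\ell_e(\psi)^2)$. So $\psi$ extends to an equivariant homeomorphism that maps each face to a geodesic triangle with sides of length $O(\lambda)$. As balls in $(\tS,d')$ are convex, such a triangle has $d'$-diameter $O(\lambda)$. The lemma follows from~\eqref{eq:compare}.
\end{proof}

\mainDraw*
\begin{proof}
Let $T$ be the second barycentric subdivision of the embedding of $G$. Pushing the edges of a cycle of $T$ into the faces of $G$ gives a homotopic curve that meets $G$ only at vertices of this cycle. Hence, $T$ has edge-width at least $w$. Apply Lemmas~\ref{L:coarse}--\ref{L:homeo}, and pull the tiling back along the homeomorphism. Now every face of $\tT$ has diameter $O(\log(gw)/w)$. Each face of $\tG$ is a union of faces of $\tT$ whose vertices are within two edges of its center. So it satisfies the same bound, up to a constant factor.
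\end{proof}

\section{Countries and Holes}\label{S:countries}

In this section and the next two, $G$ is a $3$-connected graph embedded in $\Sigma$ with face-width at least $C\log g$, where $C$ is a sufficiently large absolute constant.

Take the tiling from Theorem~\ref{thm:draw}, add one diagonal to each square, and lift the result to $\tS$. We obtain a $\Pi$-invariant triangulation $\Lambda$ of the plane, whose vertices we call \emph{nodes}. The group $\Pi$ acts freely and transitively on the nodes. The edges of $\Lambda$ are geodesics of a $\mathrm{CAT}(0)$ space, so $\Lambda$ is indeed simple. By Observation~\ref{O:tri}(c), it is $3$-connected.

For a node $v$, let $b_v\colon\tS\to[0,1]$ be its barycentric coordinate. That is, $b_v$ is affine on each triangle of $\Lambda$, equals $1$ at $v$, and vanishes at all other nodes. Two points are \emph{$t$-close} if each coordinate differs between them by at most $t$. The coordinates are $\sqrt2$-Lipschitz. So, by Theorem~\ref{thm:draw} and the choice of $C$,
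\begin{equation}\label{eq:small}
\text{any two points of a closed face of $\tG$ are $\eps$-close, where $\eps=10^{-3}$.}
\end{equation}

\begin{definition}[\textbf{Countries and holes}]
A \emph{family of countries} consists of pairwise disjoint connected sets $A_v\subseteq V(\tG)$, one for each node $v$, such that $\gamma A_v=A_{\gamma v}$ for all $\gamma\in\Pi$. Its \emph{holes} are the vertex sets of the components of $\tG-\bigcup_vA_v$. The family is \emph{$k$-connected} if each country induces a $k$-connected graph.
\end{definition}

We order families by inclusion. Enlarging disjoint highly connected subgraphs until they are maximal is a device from Thomassen's work on graph partitions~\cite{ThoPart}. The drawing lets us keep this growth under control.

\begin{lemma}\label{L:countries}
Let $j\in\{0,1\}$, where $j=1$ is allowed only if $G$ is a triangulation. There is a maximal $(2+j)$-connected family of countries with the following properties.
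\begin{enumerate}
\item[(H1)] All countries and holes are finite, and every hole is adjacent to at most three countries.
\item[(H2)] A cycle of $\tG$ that meets at most two countries encloses no vertex of any other country.
\item[(H3)] Two distinct holes that are each adjacent to three countries are at distance at least $10$ in $\tG$.
\end{enumerate}
If $j=1$, then the union of all countries is connected.
\end{lemma}
\begin{proof}
For a node $v$, let $R_v=\{b_v\geq0.7\}$. For each triangle $uvz$ of $\Lambda$ and each of its sides $uv$, the segment
\[\{p\in uvz:\ b_z(p)=0.1,\ b_u(p)\leq0.7,\ b_v(p)\leq0.7\}\]
is called a \emph{gate}. It joins $R_u$ to $R_v$, and $b_u,b_v\geq0.2$ on it. Points of distinct gates differ by at least $0.1$ in some coordinate. The same is true for points of distinct sets $R_v$, and for points of a gate and of a set $R_v$ that it does not join.

\medskip
\noindent\textbf{The initial family.}
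All choices are made equivariantly. Let $\mathcal F_v$ initially be the set of closed faces of $\tG$ that meet $R_v$. Let $B_v$ be the set of vertices within graph distance $j$ of these faces. Orient the gates. For a gate $\sigma$ from $R_u$ to $R_v$, choose a sequence of closed faces that meet $\sigma$, such that consecutive faces share an edge, the first meets $R_u$, and the last meets $R_v$. Let $f$ be the first face in this sequence with a vertex $x$ within distance $j$ of $B_v$. By~\eqref{eq:small}, $f$ is not the initial face. Add all faces that precede $f$ to $\mathcal F_u$.

After doing this for all gates, let $A^0_v$ be the set of vertices within distance $j$ of the faces in $\mathcal F_v$. These sets are finite. The part added along a gate into $R_v$ avoids $B_v$ by construction, and it is $2\eps$-close to the gate. Hence, the sets $A^0_v$ are pairwise disjoint, and $b_v\geq0.19$ on $A^0_v$. The faces of $\mathcal F_v$ are bounded by cycles and are linked through shared edges. So $\tG[A^0_v]$ is $2$-connected. For $j=1$, it is $3$-connected by Observation~\ref{O:tri}(c).

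For the gate $\sigma$ above, draw a curve from $R_u$ through the added faces and through $f$ to $x$. Continue along at most $2j$ edges to a face that meets $R_v$, and through that face to $R_v$. We call this curve the \emph{barrier} of $\sigma$. Each of its points is $4\eps$-close to a point of $\sigma$. If $j=0$, then $x\in A^0_v$. If $j=1$, then $f$ is a triangle, so $x$ lies in $A^0_u$ and has a neighbor in $A^0_v$. In both cases,
\begin{equation}\label{eq:barrier}
\text{the barrier meets $\tG$ only within $\tG[A^0_u\cup A^0_v]$.}
\end{equation}
For $j=1$, we have also shown that adjacent nodes have adjacent countries.

Define the \emph{zone} of a triangle $uvz$ of $\Lambda$ to be $\{b_u,b_v,b_z\geq0.09\}$, and the \emph{zone} of an edge $uv$ to be $\{b_u+b_v\geq0.89\}$.

\begin{claim}\label{C:zone}
Every hole of the initial family lies in the zone of a triangle or an edge of $\Lambda$, and it is adjacent only to the countries of the nodes of that triangle or edge.
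\end{claim}
\begin{proof}
Thicken each gate to a \emph{strip} by replacing the condition $b_z=0.1$ with $0.09\leq b_z\leq0.11$. The strips are disjoint quadrilaterals. The complement of all strips and all sets $R_v$ has one component for each triangle and one for each edge of $\Lambda$. A strip has its two ends on sets $R_v$, and its two long sides on two of these components. Each component, together with its adjacent strips, lies in the corresponding zone.

The subgraph induced by a hole avoids every $R_v$, and by~\eqref{eq:barrier} it avoids every barrier. Each barrier contains a subcurve that joins the two ends of its strip within the strip. So no path in a hole crosses a strip from one long side to the other, and the hole lies in one zone. If $t$ is not a node of the corresponding triangle or edge, then $b_t\leq0.11$ on the zone, while $b_t\geq0.19$ on $A^0_t$. By~\eqref{eq:small}, the hole is not adjacent to $A^0_t$.
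\end{proof}

\noindent\textbf{The maximal family.}
Zones are compact, so the initial holes are finite. Let $(A_v)$ be any family of countries that contains $(A^0_v)$. Since $A_v$ is connected, every vertex of $A_v\setminus A^0_v$ lies in an initial hole adjacent to $A^0_v$. Thus, $A_v$ lies in a fixed finite set, and we can choose $(A_v)$ to be a maximal $(2+j)$-connected family. Each of its holes lies in an initial hole $X^0$, and is adjacent to $A_v$ only if $X^0$ is adjacent to $A^0_v$. Hence, Claim~\ref{C:zone} holds for $(A_v)$ as well. This gives (H1), and the last assertion of the lemma is inherited from the initial family.

For (H2), let $W$ be the set of nodes whose countries avoid the cycle. As $\Lambda$ is $3$-connected, $W$ is connected and infinite. Consider the union of the sets $R_v\cup\tG[A_v]$, for $v\in W$, and of the barriers between nodes of $W$. This union is connected and unbounded, and by~\eqref{eq:barrier} it avoids the cycle. So it lies outside the cycle.

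For (H3), suppose first that the two holes are adjacent to the same three countries. These five sets form a plane $K_{2,3}$ minor. Then one of the three countries is enclosed by a cycle through the two holes and the other two countries, contrary to (H2). So the two holes lie in the zones of distinct triangles. Some coordinate is therefore at least $0.09$ on one hole and $0$ on the other, and (H3) follows from~\eqref{eq:small}.
\end{proof}

We record two consequences for the family of Lemma~\ref{L:countries}.

\begin{observation}\label{O:country}
Let $A$ be a country.
\begin{enumerate}
\item[(a)] Every hole is disjoint from its images under the nontrivial elements of $\Pi$. The set $A$, together with one hole from each orbit, contains exactly one lift of each vertex of $G$.
\item[(b)] If every hole is adjacent to three countries, then the outer cycle of $\tG[A]$ encloses only vertices of $A$.
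\end{enumerate}
\end{observation}
\begin{proof}
The group $\Pi$ permutes the holes. The stabilizer of a finite set is finite, and hence trivial. Since $\Pi$ acts freely and transitively on the countries, (a) follows. By (H2), the outer cycle of $\tG[A]$ encloses no other country. So it encloses no hole that is adjacent to another country, which gives (b).
\end{proof}

\section{Hamiltonian Cycles}\label{S:ham}

Let $G$ now be a $5$-connected triangulation, and take the family of Lemma~\ref{L:countries} with $j=1$. By Observation~\ref{O:lift}, every cycle of $\tG$ that encloses a vertex has length at least $5$.

\subsection{Covering a Hole}

\begin{lemma}\label{L:shape}
Every hole $X$ is the set of vertices enclosed by a cycle $Z$ of length $5$ or $6$ with no chord inside. The cycle $Z$ meets exactly three countries, each in one vertex or in two consecutive vertices.
\end{lemma}
\begin{proof}
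Let $M$ be the subgraph induced by all countries. Let $F$ be the union of $X$ and the open edges and faces incident with $X$. This is a bounded face of the connected graph $M$, so it is an open disk with a closed boundary walk. The vertex set of this walk is $N(X)$. At each corner $a^-aa^+$ of the walk, the neighbors of $a$ inside the corner form a nonempty path in $X$ that joins $a^-$ to $a^+$. Here $a^-\neq a^+$, as $M$ has minimum degree at least $3$.

Suppose that $a^-$, $a$ and $a^+$ lie in one country. Adding this path to the country preserves $3$-connectivity, since each new vertex has three internally disjoint paths to $a^-$, $a$ and $a^+$. By Observation~\ref{O:country}(a), the addition can be made equivariantly, contrary to maximality. So the walk splits into maximal runs of vertices from one country, each with at most two vertices.

Suppose that two runs belong to the same country $A$. Join a corner of one run to a corner of the other through $X$, and complete this to a cycle using a path in $A$. The cycle cuts $F$ into two parts, which lie on opposite sides of it. Each part has a vertex of another country on its boundary. This contradicts (H2).

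Thus, the walk is a cycle $Z$ with at most two vertices in each country. As $|N(X)|\geq5$, the lemma follows from (H1).
\end{proof}

\begin{lemma}\label{L:detour}
For every hole $X$, its cycle $Z$ has an edge $a_1a_2$ with both ends in one country such that $\tG[X\cup\{a_1,a_2\}]$ has a Hamiltonian path from $a_1$ to $a_2$.
\end{lemma}
\begin{proof}
Consider an edge $e=a_1a_2$ of $Z$ with both ends in one country. Write $Z=a_1a_2z_1\cdots z_k$, where $k\in\{3,4\}$, and let $H_e=\tG[X\cup\{a_1,a_2\}]$.

\begin{claim}
The edge $e$ can be chosen so that $H_e$ is $2$-connected.
\end{claim}
\begin{proof}
The graph $H_e$ is connected. Suppose that it has a cut vertex $y$. Some component $Y$ of $H_e-y$ lies in $X$, and $N(Y)\subseteq\{y,z_1,\ldots,z_k\}$. Hence, $k=4$. By Observation~\ref{O:tri}(a), these five vertices form a cycle around $Y$ in the closed disk bounded by $Z$. As $Z$ has no chord inside, $y$ lies in $X$ and is adjacent to the opposite vertices $z_1$ and $z_4$ of the hexagon $Z$. In particular, $|X|\geq2$.

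In a hexagon, there are three choices for $e$, and they give three different pairs of opposite vertices. Suppose that two choices fail. The two paths of length two between opposite vertices cross, so they have the same middle vertex $y$. They divide the disk into four regions bounded by cycles of length at most $4$. These regions contain no vertices, so $X=\{y\}$, a contradiction.
\end{proof}

Fix such an edge $e$. The outer cycle of $H_e$ contains $e$ and every vertex with a neighbor among $z_1,\ldots,z_k$. Let $x\in X$ be the third vertex of the inner face at $z_2z_3$. Apply Proposition~\ref{P:tutte} to $e$ and an outer edge at $x$, and let $P$ be the resulting cycle.

Suppose that $H_e-V(P)$ has a component $Y$. It has at least five neighbors in $\tG$ and at most three in $H_e$, so it is adjacent to some $z_i$. Thus, it meets the outer cycle of $H_e$, and has at most two neighbors in $H_e$. Hence, $Y$ is adjacent to three vertices $z_h,z_i,z_l$ with $h<i<l$. A $z_h$--$z_l$ path through $Y$ separates $z_i$ from $a_1$ in the disk bounded by $Z$. But $i\in\{2,3\}$, so $z_i$ is adjacent to $x$, and $P$ joins $x$ to $a_1$ while avoiding this path. This is a contradiction. So $P$ is Hamiltonian, and $P-e$ is the required path.
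\end{proof}

\subsection{Prescribing Many Boundary Edges}

Proposition~\ref{P:tutte} prescribes only two edges, whereas we need one for each orbit of holes. We trade one unit of connectivity for any number of distant edges. For results of this type on $5$-connected triangulations of the sphere, see B\"ohme, Harant and Tk\'a\v{c}~\cite{BHT}.

\begin{lemma}\label{L:force}
Let $H$ be a near-triangulation with an interior vertex and a chordless outer cycle $O$. Suppose that every nonempty set of interior vertices has at least five neighbors. Let $F$ be a set of edges of $O$ at pairwise distance at least $3$ in $H$. Then $H$ has a Hamiltonian cycle that contains $F$.
\end{lemma}
\begin{proof}
The cycle $O$ has length at least $5$. For $e=a_1a_2\in F$, let $a_0a_1a_2a_3$ be the subpath of $O$ around $e$, and let $t_e$ be the third vertex of the inner face at $e$. By Observation~\ref{O:tri}(b), $t_e$ is an interior vertex. Contract $e$ to a vertex $z_e$, and keep only three edges at $z_e$, one to each of $a_0$, $t_e$ and $a_3$. Doing this for all $e\in F$ gives a plane graph $H'$ with an outer cycle $O'$ and the same interior vertices as $H$.

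\begin{claim}\label{C:four}
Every connected set $Y$ of interior vertices has at least four neighbors in $H'$.
\end{claim}
\begin{proof}
Suppose not. By Observation~\ref{O:tri}(a), some cycle of $H$ with vertices in $N_H(Y)$ encloses $Y$. Let $Z$ be a shortest one. It is induced and has length at least $5$, and at most three of its vertices are not ends of edges in $F$. If $Z$ met two edges of $F$, then it would have at least four such vertices, by the distance assumption. So $Z$ consists of both ends of one edge $e\in F$ and three further vertices, and $e$ is an edge of $Z$.

These three vertices are all the neighbors of $Y$ in $H'$. By Observation~\ref{O:tri}(b), the vertices enclosed by $Z$ form a connected set that contains $t_e$. As $Y$ has no neighbor in this set, the set equals $Y$. Then $z_e$ is a fourth neighbor of $Y$, a contradiction.
\end{proof}

Next, we check that $H'$ is $3$-connected. Let $S$ be a set of two vertices. If $S\subseteq V(O')$, then $H'-S$ is connected, because the interior vertices form a connected set adjacent to every vertex of $O'$. Otherwise, $O'-S$ is connected, and a second component of $H'-S$ would contradict Claim~\ref{C:four}.

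Let $P$ be a cycle of $H'$ given by Proposition~\ref{P:tutte}. A component of $H'-V(P)$ cannot meet $O'$, by $3$-connectivity. It cannot avoid $O'$ either, by Claim~\ref{C:four}. So $P$ is Hamiltonian. At each $z_e$, it uses one of the paths $a_0z_ea_3$, $a_0z_et_e$ and $t_ez_ea_3$. Replace this path by $a_0a_1a_2a_3$, $a_0a_1a_2t_e$ or $t_ea_1a_2a_3$, respectively. The result is a Hamiltonian cycle of $H$ that contains $F$.
\end{proof}

\mainHam*
\begin{proof}
Fix a country $A$, and let $H=\tG[A]$. By Lemma~\ref{L:shape} and Observation~\ref{O:country}(b), $H$ is a near-triangulation, and its interior vertices have all of their neighbors in $A$. So every nonempty set of interior vertices has at least five neighbors in $H$. As $H$ is $3$-connected, its outer cycle is chordless and encloses a vertex.

From each orbit of holes, choose a hole $X$ and an edge $e_X$ as in Lemma~\ref{L:detour}. After translating them, we may assume that $e_X$ is an edge of $H$. It lies on the outer cycle of $H$, because one of its faces has a vertex in $X$. By (H3), these edges are at pairwise distance at least $8$. Lemma~\ref{L:force} gives a Hamiltonian cycle of $H$ through all of them. Replace each $e_X$ by the path from Lemma~\ref{L:detour}. By Observation~\ref{O:country}(a), the resulting cycle of $\tG$ contains exactly one lift of each vertex of $G$. Its projection is a contractible Hamiltonian cycle.
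\end{proof}

\section{Spanning Walks}\label{S:walk}

\mainWalk*
\begin{proof}
Take the family of Lemma~\ref{L:countries} with $j=0$. Suppose that a hole has two neighbors in one country. Adding a path between them through the hole keeps the country $2$-connected. By Observation~\ref{O:country}(a), this can be done equivariantly, contrary to maximality. So, by (H1), every hole has at most three neighbors, all in different countries. By Observation~\ref{O:lift}, every hole has exactly three neighbors, and there are no holes if $G$ is $4$-connected.

Fix a country $A$. By Observation~\ref{O:country}(b), the interior vertices of $\tG[A]$ have all of their neighbors in $A$. Hence, by Observation~\ref{O:lift}, $\tG[A]$ is a circuit graph, and Proposition~\ref{P:walk} gives a $2$-walk $W$ of it. If $G$ is $4$-connected, then $W$ projects to a $2$-walk of $G$.

In general, choose from each orbit a hole $X$ with $N(X)=\{a,b,c\}$ and $a\in A$. Let $K$ be obtained from $\tG[N[X]]$ by adding the missing edges of the triangle $abc$. By Observation~\ref{O:lift}, $K$ is $3$-connected, and the unique infinite component of $\tG-\{a,b,c\}$ is adjacent to each of $a$, $b$ and $c$. The new edges can be drawn along a tree in that component, so $K$ is planar. Thus, $K-b$ is a circuit graph with $a$ and $c$ on its outer cycle.

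Take a $2$-walk of $K-b$ that visits each of $a$ and $c$ once, and delete $c$ from it. What remains is a walk in $\tG[X\cup\{a\}]$. If its ends differ, join them by a path whose internal vertices lie in $X$. We obtain a closed walk that visits $a$ once, and each vertex of $X$ between one and three times. Insert it into $W$ at $a$, which adds one visit to $a$.

By (H3), distinct holes use distinct vertices $a$. So, after all insertions, no vertex is visited more than three times. By Observation~\ref{O:country}(a), the walk projects to a $3$-walk of $G$.
\end{proof}

\section{The Lower Bound}\label{S:lower}

We start from one decomposition of a surface with many more faces than vertices, and pass to congruence covers, in the manner of Buser and Sarnak~\cite{BS}.

\mainLower*
\begin{proof}
Glue the orientable surface $\Sigma_0$ with five handles from a $20$-gon in the standard way. Divide the polygon into six pentagons by diagonals. There is one vertex, and it has degree $30$. Making each pentagon a regular hyperbolic pentagon with angles $2\pi/30$ gives a hyperbolic metric on $\Sigma_0$. Add a vertex at the center of each pentagon, and join it to the five corners. Let $G_0$ be the resulting graph.

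Its lift is a geodesic triangulation of the hyperbolic plane, with minimum degree $5$, in which every triangle has area $8\pi/15$. A geodesic polygon with at most four sides has area less than $2\pi<5\cdot8\pi/15$. So no cycle of length at most $4$ in the lift encloses a vertex.

The group $\pi_1(\Sigma_0)$ is a subgroup of the reflection group of the right-angled pentagon~\cite{Scott}. The Tits representation embeds the latter group in $\mathrm{GL}_5(\mathbb Z)$. For a large integer $q$, the elements of $\pi_1(\Sigma_0)$ that are congruent to the identity modulo $q$ form a normal subgroup of some index $n\leq q^{25}$. Let $G$ be the lift of $G_0$ to the corresponding cover, whose Euler genus is $8n+2$. A nontrivial element of this subgroup has an entry of absolute value at least $q-1$. On the other hand, a closed walk of length $k$ in $G_0$ is represented, up to conjugacy, by a matrix with entries of absolute value $2^{O(k)}$. Hence, $G$ has edge-width $\Omega(\log q)$. Choose $q$ as large as possible subject to $8q^{25}+2\leq g$. Then $G$ is a triangulation of face-width $\Omega(\log g)$.

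Suppose that $G-S$ is disconnected, where $|S|\leq4$, and let $Y$ be one of its components. Modulo $2$, the boundary of the set of faces incident with $Y$ is a sum of cycles of $G[S]$. Each of these cycles is contractible and encloses no vertex, so it bounds a set of faces with all vertices in $S$. Adding up all of these sets of faces modulo $2$, we obtain a nonempty set with zero boundary. This set must contain all faces of $G$. But it misses the faces incident with any other component of $G-S$, a contradiction. So $G$ is $5$-connected.

Finally, deleting the $n$ lifts of the original vertex leaves $6n$ isolated vertices. Deleting $n$ vertices from a graph with a $5$-walk, or with a spanning tree of maximum degree at most $5$, leaves at most $5n$ components. Hence, $G$ has neither.
\end{proof}

\section{Conclusion}\label{S:conc}

We showed that $\Theta(\log g)$ is the face-width needed in Yu's theorems on Hamiltonian cycles and spanning walks, and in the spanning tree theorems of Thomassen and of Ellingham and Gao. The genus enters our upper bounds only through Theorem~\ref{thm:draw}. We made no attempt to optimize the constants.

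Theorem~\ref{thm:ham} is proved for triangulations only, and we do not know whether logarithmic face-width suffices for all $5$-connected embedded graphs. Our proof needs wheels to build $3$-connected countries, and a graph with large faces may have no $3$-connected subgraph inside a disk. It is also natural to ask whether $\log(gw)$ can be replaced by $\log g$ in Theorem~\ref{thm:draw} for all $w$, and whether the square tiling can be replaced by a hyperbolic metric.

\end{document}
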